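\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\bu}{\bar u}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Non-uniqueness for thin films]{Non-uniqueness of non-negative solutions with zero contact angle for thin films driven by capillarity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35A02, 35K35, 35K65, 35Q35, 76A20}
\keywords{Thin Film equation; degenerate parabolic system; non-uniqueness; zero contact angle}

\begin{document}

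\begin{abstract}
We prove that non-negative solutions of $\p_tu+\p_x(u\p_x^3u)=0$ which have zero contact angle and dissipate energy and entropy are not determined by their initial data. The data can be chosen of class $C^k$, for any $k$, with a single non-degenerate zero. It follows that the global weak solutions of the system modeling two thin films in a porous medium are not unique. We also show that, when both fluids are present, all these solutions converge in $H^1$ to the flat state at the optimal exponential rate.
\end{abstract}

\maketitle

\section{Introduction and the main results}\label{S:1}

This paper is concerned with the degenerate parabolic system
\begin{equation}\label{eq:S}
\left\{
\begin{aligned}
\p_tf&=-\p_x\left[f\p_x^3(Af+Bg)\right],\\
\p_tg&=-\p_x\left[g\p_x^3(f+g)\right],
\end{aligned}
\right.
\qquad (t,x)\in(0,\infty)\times(0,L),
\end{equation}
where $A>B>0$ and the first and third derivatives of $f$ and $g$ vanish at $x=0,L$. It was derived in \cite{EMM} for the thicknesses $f,g\geq0$ of two fluid layers which move in a porous medium under surface tension. When $f=0$, it reduces to the Thin Film equation with linear mobility
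\begin{equation}\label{eq:TFE}
\p_tu+\p_x(u\p_x^3u)=0.
\end{equation}
We write primes for spatial derivatives and use the functionals
\[
E(u):=\frac12\int|u'|^2\,dx,\qquad \cH(u):=\int (u\ln u-u+1)\,dx,
\]
as well as $\E_1(f,g):=E(f)+\frac{B}{A-B}E(f+g)$ and $\E_2(f,g):=\cH(f)+B\cH(g)$.

Matioc \cite[Theorem 1.1]{M} proved that all non-negative $f_0,g_0\in H^1$ give rise to a global \emph{weak solution} of \eqref{eq:S}. This is a pair of continuous non-negative functions in $L_\infty(0,T;H^1)\cap L_2(0,T;H^2)$, for all $T>0$, with constant masses and $f'=g'=0$ at $x=0,L$, such that
\begin{align*}
&\int(f(T)-f_0)\psi\,dx+\int_0^T\!\!\int(Af+Bg)''(f\psi')'\,dxdt=0,\\
&\int(g(T)-g_0)\psi\,dx+\int_0^T\!\!\int(f+g)''(g\psi')'\,dxdt=0
\end{align*}
whenever $\psi\in H^2$ and $\psi'(0)=\psi'(L)=0$, and such that
\begin{align}
&\E_2(f,g)(T)+\int_0^T\!\!\int(A-B)|f''|^2+B|(f+g)''|^2\leq\E_2(f_0,g_0),\label{eq:E2}\\
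&\E_1(f,g)(T)+\frac1{A-B}\iint_{\{fg>0,\,t<T\}}f|(Af+Bg)'''|^2+Bg|(f+g)'''|^2\leq\E_1(f_0,g_0),\label{eq:E1}
\end{align}
the latter for almost all $T$. (The factor $1/(A-B)$ is the one given by the proof in \cite{M}.) Two questions are left open there: whether these solutions are unique, and whether they converge exponentially in $H^1$. Existence was later obtained on $\R$ and $\R^2$, with gravity, in \cite{LM}. Exponential decay was proved in \cite{BG} under a size restriction on the data in the Wiener algebra.

The first question is open already for \eqref{eq:TFE}. Beretta, Bertsch, and Dal Passo \cite{BBD} showed that weak solutions are not unique if no contact angle is imposed; see \cite{CKV} for another mechanism, with other mobilities. They asked whether the zero contact angle condition, that is $u(t)\in C^1$ for almost all $t$, restores uniqueness \cite[p.~178]{BBD}. Uniqueness is known for a Dirac mass as initial datum \cite{MMT} and within regular classes of solutions of the free boundary problem \cite{GKO,GK,J,S}. Taranets and Chugunova \cite{TC} have recently proved it under structural conditions at the contact points, and they record that the question of \cite{BBD} is unanswered.

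We answer this question negatively for \eqref{eq:TFE}. Given $0\leq u_0\in H^1$, we call $u$ a \emph{strong solution} of \eqref{eq:TFE} if
\begin{itemize}
\item[(S1)] $u\geq0$ is continuous on $[0,\infty)\times[0,L]$, belongs to $L_\infty(0,T;H^1)\cap L_2(0,T;H^2)$ for all $T$, and $u'=0$ at $x=0,L$ for almost all $t$;
\item[(S2)] $\sqrt u\,u'''\in L_2(\{u>0\})$, and the flux $j:=uu'''\mathbf 1_{\{u>0\}}$ satisfies $\int(u(t)-u_0)\psi=\int_0^t\!\int j\psi'$ for all $t\geq0$ and $\psi\in H^1$;
\item[(S3)] $E(u(t))+\int_s^t\!\int_{\{u>0\}}u|u'''|^2\leq E(u(s))$ for $s=0$ and almost all $s>0$, and for all $t>s$.
\end{itemize}
By (S1), the contact angle is zero for almost all times. Strong solutions exist for every such $u_0$ by \cite{BF}; see also \cite{BBD,BP}. The inequality (S3) is usually stated for $s=0$ only. However, the approximations of \cite{BF} satisfy the energy identity and are bounded in $L_2(0,T;H^2)$, so (S3) follows as in Lemma \ref{L:1}$(iii)$ below.

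\begin{thm}\label{T:1}
Let $k\in\N$. There exist $T>0$ and $u_0\in C^k([0,L])$ with the following properties:
\begin{itemize}
\item[$(1)$] $u_0$ has exactly one zero $x_0\in(0,L)$, with $u_0''(x_0)>0$. Elsewhere $u_0$ is positive and smooth, and it satisfies the boundary conditions.
\item[$(2)$] There are strong solutions $u_1,u_2$ of \eqref{eq:TFE} starting from $u_0$ such that $u_1(t)\neq u_2(t)$ for all $t\in(0,T]$.
\end{itemize}
On $(0,T]$, the solution $u_1$ consists of two separated droplets of constant masses. The solution $u_2$ is a limit of solutions with positive data, and it carries mass from one droplet to the other.
\end{thm}

\begin{cor}\label{C:1}
For all $A>B>0$ and $k\in\N$ there are non-negative data of class $C^k$ for which \eqref{eq:S} has two distinct global weak solutions. If $B<1<A$, both $f_0$ and $g_0$ can be taken positive except at one point.
\end{cor}

We do not treat other mobilities, nor data which are $C^\infty$ across the zero. The next result shows that the zero is needed for an immediate loss of uniqueness, and it settles the second question of \cite{M}. For the Thin Film equation, decay in $H^1$ is due to Tudorascu \cite{T}.

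\begin{thm}\label{T:2}
Let $(f,g)$ be any weak solution of \eqref{eq:S}.
\begin{itemize}
\item[$(1)$] If $f,g>0$ on $[0,T]\times[0,L]$, then every weak solution with the same data equals $(f,g)$ on $[0,T]$.
\item[$(2)$] If the mean values $\bar f,\bar g$ of the data are positive, then $f$ and $g$ are positive for large times and
\[
\|f(t)-\bar f\|_{H^1}+\|g(t)-\bar g\|_{H^1}\leq Ce^{-\omega t},\qquad t\geq0.
\]
Here $\omega$ is $(\pi/L)^4$ times the smaller eigenvalue of $\left(\begin{smallmatrix}A\bar f&B\bar f\\ \bar g&\bar g\end{smallmatrix}\right)$. This rate is optimal.
\end{itemize}
\end{thm}

The idea behind Theorem \ref{T:1} is the following. Two droplets almost touch, their contact points travel at speed one, and their curvatures there differ by $\eta(t)\approx2t^p$. If they are joined by a neck of height $h$, this pressure difference drives a flux $\dot m\approx\eta\sqrt h/\pi$ through it; pressure driven necks of this kind go back to \cite{CDG}. Because the contact point moves, the transferred mass $m$ lifts the neck in turn, and $h\approx m/12$. The resulting equation $\dot m\approx c\,\eta\sqrt m$, $m(0)=0$, has more than one solution. The proof uses only time averaged inequalities corresponding to these two heuristic relations.

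The paper is organized as follows. In Section \ref{S:2} we construct $u_0$ and $u_1$. In Section \ref{S:3} we show that, when the film is lifted by an arbitrarily small amount, a definite mass crosses the neck (Proposition \ref{P:1}). The theorems are proved in Sections \ref{S:4} and \ref{S:5}.

\section{The separated droplets}\label{S:2}

After a translation and a rescaling of $x$ and $t$, we work in Sections \ref{S:2}--\ref{S:4} on $I:=(-1,1)$. Spatial integrals are over $I$ unless stated otherwise.

\subsection{\bf Properties of strong solutions}
We first collect some standard facts.

\begin{lemma}\label{L:1}
Let $u$ be a strong solution.
\begin{itemize}
\item[$(i)$] For almost all $t$ we have $\int j\psi=-\int u''(u\psi)'$ for all $\psi\in H^1_0$. The function $M:=uu''-|u'|^2/2$ satisfies $M'=j$ and vanishes at the zeros of $u$ in $I$.
\item[$(ii)$] $\cH(u(t))+\int_0^t\!\int|u''|^2=\cH(u_0)$ for all $t\geq0$.
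\item[$(iii)$] Any sequence of strong solutions whose data converge in $H^1$ has a subsequence converging locally uniformly to a strong solution.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ Let $\chi$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Then
\[
\int j\psi\chi(u/\e)=-\int u''(u\psi)'\chi(u/\e)-\int\psi u'u''\,(u/\e)\chi'(u/\e).
\]
Since $u'=u''=0$ almost everywhere on $\{u=0\}$, the identity follows by dominated convergence. It says that $M'=j$, so $M$ is continuous. Near a zero $x_1$ we have $u=O(|x-x_1|^{3/2})$ and $u'=O(|x-x_1|^{1/2})$. Hence the mean values of $M$ around $x_1$ tend to zero.

$(ii)$ Testing with $\ln(u+\e)$ and using $(i)$, we get
\[
\frac d{dt}\cH(u+\e)=-\int\frac{u|u''|^2}{u+\e}-\int\frac{\e}{u+\e}\,\frac{|u'|^2}{u+\e}\,u''.
\]
Moreover $\int|u'|^4/(u+\e)^2=3\int|u'|^2u''/(u+\e)$, so that $\||u'|^2/u\|_{L_2(\{u>0\})}\leq3\|u''\|_2$. We let $\e\to0$ by dominated convergence.

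$(iii)$ By (S3) and $(ii)$, the sequence $(u_l)$ is bounded in $L_\infty(0,T;H^1)\cap L_2(0,T;H^2)$, and $(\p_tu_l)$ is bounded in $L_2(0,T;(H^1)')$. By \cite[Corollary 4]{Si}, a subsequence converges to some $u$ uniformly and in $L_2(0,T;H^1)$, for every $T$. For each $\e>0$, the third derivatives converge weakly in $L_2(\{u>\e\})$, while the fluxes are eventually $O(\sqrt\e)$ in $L_2(\{u\leq\e\})$. This gives (S2). Lower semicontinuity gives (S3) for $s=0$ and for almost every $s$, since along a further subsequence $u_l(s)\to u(s)$ in $H^1$ for almost all $s$.
\end{proof}

\subsection{\bf The initial datum and the first solution}
We use the short time theory of Giacomelli and Kn\"upfer \cite{GK} in the following form.

\medskip
\emph{Let $v_0$ be smooth on a compact interval and positive in its interior, with $v_0=v_0'=0<v_0''$ at both end points. Consider \eqref{eq:TFE} as a free boundary problem for a positive function $v$, with $v=v'=0$ at two contact points which move with velocity $v'''$. This problem has, for a short time, a unique classical solution starting from $v_0$. For any $l\in\N$, the solution and the contact points are of class $C^l$ on a short time interval, up to the free boundary and up to $t=0$.}
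\medskip

Only finitely many derivatives are used below. We fix $l$ large in terms of the number $p$ which we now introduce, and we call $C^l$ functions smooth. Fix an integer $p\geq1200$ with $2p+1\geq k$, and set
\[
q:=5p,\qquad W(\xi):=\xi^2+\xi^3/6.
\]
Note that $W(x-t)$ solves \eqref{eq:TFE}.

Let $a,s$ be polynomials in $t$ with $a(0)=1$ and $s(0)=0$. A formal series $\sum_{i\geq2}c_i(t)(x-s(t))^i$ with $c_2=a$ and $c_3=\dot s/6$ solves \eqref{eq:TFE} if and only if
\[
\dot c_i+(i+1)\sum_{d=4}^{i+2}d(d-1)(d-2)\,c_d\,c_{i+4-d}=0,\qquad i\geq2.
\]
These relations determine $c_4,c_5,\dots$ recursively as power series in $t$. We use the two choices
\[
(a,s)=(1+t^p,\ t)\quad\text{on the left},\qquad (a,s)=(1,\ t+t^q)\quad\text{on the right}.
\]
Give $t$ the weight $2$ and $x-s(t)$ the weight $1$. By induction on $i$, both series differ from $W(x-s(t))$ only by terms of weight at least $2p+2$.

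By Borel's lemma there is $u_0^-\in C^\infty([-2,0])$, positive in $(-2,0)$ and even about $-1$, whose Taylor series at $x=0$ is the left series at $t=0$. We choose $u_0^+\in C^\infty([0,2])$, even about $1$, in the same way from the right series. Let $u_0:=u_0^-$ on $[-1,0]$ and $u_0:=u_0^+$ on $[0,1]$. Then $u_0-W$ vanishes to order $2p+2$ on both sides of $0$. Thus $u_0\in C^{2p+1}(\bar I)$, and Theorem \ref{T:1} $(1)$ holds.

Let $u^\pm$ be the classical solutions starting from $u_0^\pm$, and let $s^\pm(t)$ be their contact points issuing from $0$. By uniqueness, $u^\pm$ is even about $\pm1$. The equation determines the Taylor expansion of $u^\pm$ at $(0,0)$ from that of $u_0^\pm$, and $(u^\pm)'=0$ then determines that of $s^\pm$. These expansions are therefore the ones prescribed above. In particular,
\begin{equation}\label{eq:gap}
s^-(t)=t+O(t^{q+1}),\qquad s^+(t)=t+t^q+O(t^{q+1}).
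\end{equation}
So $s^-<s^+$ on some interval $(0,T]$. Extending $u^\pm$ by zero, we set $u_1:=u^-+u^+$ on $[0,T]\times\bar I$. This function satisfies (S1) and (S2), and (S3) with equality. We continue it after time $T$ by any strong solution. Since $t<s^+(t)$, we have
\begin{equation}\label{eq:u1}
\int_{-1}^tu_1(t,x)\,dx\leq\int_{-1}^0u_0\,dx,\qquad 0<t\leq T.
\end{equation}

\subsection{\bf A comparison function}
From now on $\xi:=x-t$. For functions which are smooth on either side of $\xi=0$, derivatives are taken pointwise, and $[F]:=F|_{\xi=0+}-F|_{\xi=0-}$. We write $H:=\mathbf 1_{\{\xi<0\}}$. The constants in $\lesssim$ and $O(\cdot)$ depend only on $p$ and $u_0$. We shall decrease $T\leq1/4$ finitely many times, again depending only on $p$ and $u_0$.

It is convenient to close the gap between the droplets. Pick $\theta\in C_c^\infty(I)$ with $\theta=1$ near $0$, and put $\Psi^\pm(t,x):=x+(s^\pm(t)-t)\theta(x)$. For $\pm\xi\geq0$ we define
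\[
\bu:=(\Psi^\pm)'\,u^\pm(t,\Psi^\pm),\qquad V:=\frac{(u^\pm)'''(t,\Psi^\pm)-\p_t\Psi^\pm}{(\Psi^\pm)'},\qquad R:=\bu'''-V.
\]
Then $\bu(0)=u_0$ and $\xi^2\lesssim\bu\lesssim\xi^2$. Near $x=\pm1$, the function $\bu$ is even and $V$ is odd about that point. Moreover $V$ is continuous, and
\begin{equation}\label{eq:bu}
\p_t\bu+(\bu V)'=0,\qquad V|_{\xi=0}=1,\qquad |R|+|R'|\lesssim t^{q-1},
\end{equation}
the last bound by \eqref{eq:gap}. In particular $\int H\bu$ is constant in time. The Taylor expansions of $u^\pm$ yield
\begin{equation}\label{eq:eta}
\eta(t):=-[\bu'']=2t^p+O(t^q),\qquad \dot\eta(t)=2pt^{p-1}+O(t^{q-1}),
\end{equation}
and, near $\xi=0$ and for $0\leq i\leq3$,
\begin{equation}\label{eq:close}
\bu=W+\xi^2r,\qquad |\p_x^ir|\lesssim(t+\xi^2)^{p-i/2},\qquad |V-1|\lesssim|\xi|(t+\xi^2)^{p-1}.
\end{equation}

\section{The lifted solutions}\label{S:3}

We set $\nu:=1/50$ and $Q:=(3-\nu)p$. This section is devoted to the following result.

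\begin{prop}\label{P:1}
There is $T>0$ with the following property. Let $t_0\in(0,T)$ and $\delta:=t_0^{Q/2}$, and let $u$ be a strong solution on $[t_0,\infty)$ with $u(t_0)=\bu(t_0)+\delta$. Then the transferred mass
\[
m(t):=\int_{-1}^tu(t,x)\,dx-\int_{-1}^{t_0}u(t_0,x)\,dx
\]
satisfies $\delta+m(t)/12\geq t^Q/2$ for all $t\in[t_0,T]$.
\end{prop}

Given such a solution, we write
\begin{gather*}
w:=u-\bu,\qquad h:=w|_{\xi=0}=u|_{\xi=0}\geq0,\qquad J:=j-u\bu''',\\
D:=\int_{\{u>0\}}\frac{J^2}{u},\qquad N:=D+E(w),\qquad n:=\sqrt N+\delta.
\end{gather*}
Note that $J=uw'''$ on $\{u>0\}\setminus\{\xi=0\}$, that $m-\int Hw$ is constant, and that
\begin{equation}\label{eq:w}
\p_tw+(J+uR+wV)'=0,\qquad \|w\|_\infty\lesssim\sqrt{E(w)}+\delta,\qquad |m|\lesssim\|w\|_\infty,
\end{equation}
because $w$ has mean value $\delta$.

\subsection{\bf Estimates at a fixed time}
The second estimate in the next lemma says that a neck of height $h$ costs a dissipation of order $\eta^2\sqrt h$.

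\begin{lemma}\label{L:2}
There is $c_0>0$ such that, for almost all $t\in(t_0,T)$ with $\|w(t)\|_\infty\leq c_0$, we have $\|w'\|_\infty\lesssim\sqrt N$, and either $h\lesssim N$ or $\eta^2\sqrt h\lesssim N$.
\end{lemma}

\begin{proof}
Let $\varrho\geq0$ be the smallest number such that $u\geq\bu/2$ for $|\xi|\geq\varrho$. Then $\varrho\lesssim\sqrt{c_0}$ and $\int_{|\xi|>\varrho}\xi^2|w'''|^2\lesssim D$. Interpolation gives $|w'|+|w''|\lesssim\sqrt N$ for $|\xi|\geq1/2$. Integrating inwards, we obtain
\begin{equation}\label{eq:out}
|w''|\lesssim\sqrt{N/|\xi|},\qquad |w'|\lesssim\sqrt N\qquad\text{for $|\xi|>\varrho$.}
\end{equation}
This proves the first claim if $\varrho=0$. Otherwise $u=\bu/2$ at a point $\xi_1=\pm\varrho$. Let $K:=\{|\xi|\leq2\varrho\}$ and $\sigma:=\varrho+\max_K|u'|$. It suffices to show that $\sigma\lesssim\sqrt N$.

On $K$ we have $u\lesssim\varrho\sigma$. For $c_0$ and $T$ small we have $u>u(\xi_1)$ outside $K$, so $u$ attains its minimum in $K$. At that point $M\geq0$. Since $M'=J+u\bu'''$, it follows that
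\begin{equation}\label{eq:M}
\max_K(-M)\lesssim\sqrt N(\varrho^2\sigma)^{1/2}+\varrho^2\sigma\lesssim\varrho^{1/2}(\sqrt N\sigma+\sigma^2).
\end{equation}
Assume that $\sigma\geq\Lambda\sqrt N$, with a large constant $\Lambda$. We distinguish two cases.

If $\max_K|u'|\geq10\varrho$, then by \eqref{eq:out} this maximum is attained in the interior of $K$. There $u>0$ and $u''=0$, so $-M=|u'|^2/2\gtrsim\sigma^2$.

If $\max_K|u'|<10\varrho$, then $\varrho\gtrsim\sigma$. By \eqref{eq:out} and \eqref{eq:close}, the numbers $u/\varrho^2$, $|u'|/\varrho$, and $u''$ at $\xi_1$ are close to $1/2$, $2$, and $2$. Hence $-M(\xi_1)\geq\varrho^2/2\gtrsim\sigma^2$.

In both cases \eqref{eq:M} gives $\sigma^2\lesssim\varrho^{1/2}\sigma^2$, which is impossible for small $c_0$. This proves the first claim.

Now let $h>C_1N$, with $C_1$ large. Then $u\geq\bu+h-C\sqrt N|\xi|\gtrsim\xi^2+h$. Thus $u$ is positive, $u''$ is continuous, and
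\[
\eta=[w'']\lesssim\sqrt N+\int\frac{|J|}{u}\lesssim\sqrt N+\sqrt D\Big(\int\frac{dx}{\xi^2+h}\Big)^{1/2}\lesssim\sqrt N\,h^{-1/4}.\qedhere
\]
\end{proof}

\subsection{\bf The relative energy}
Relative energies are a standard tool for the uniqueness of positive solutions; see for instance \cite{LiM}. Here the jump of $\bu''$ produces the additional term $\eta\dot m$.

\begin{lemma}\label{L:3}
For $T$ small we have $\|w(t)\|_\infty\lesssim t^p$ on $[t_0,T]$. There is a constant $C$ such that
\[
\mu(t):=\delta+\frac1{12}\Big(m-\frac{E(w)}{\eta}\Big)(t)+C\int_{t_0}^t\frac{\delta^2+\tau^{2q-2}}{\eta(\tau)}\,d\tau
\]
agrees almost everywhere with a non-decreasing function, again called $\mu$. It satisfies $\mu(t_0+)=\delta$ and, in the sense of distributions,
\begin{equation}\label{eq:mu}
\dot\mu\gtrsim\frac{D+E(w)/t}{\eta}.
\end{equation}
\end{lemma}

\begin{proof}
The function $P:=\bu''-\eta H$ is Lipschitz continuous, with $P'=\bu'''$ and $\p_tP=-(\bu V)'''-\dot\eta H$. We have
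\[
E(w)=E(u)-E(\bu)+\int Pw+\eta\int Hw,\qquad \frac d{dt}E(\bu)=-\int\bu V\bu'''.
\]
We test the equation for $w$, whose flux is $j-\bu V$, with $P$. Together with (S3), this gives
\[
\frac d{dt}E(w)\leq\eta\dot m-D-\int J\bu'''-\int w(\bu V)''',
\]
both in the sense of distributions and integrated from $t_0$. Since $[(\bu V)'']=-\eta$, Lemma \ref{L:1}$(i)$ and integration by parts on either side of $\xi=0$ yield
\[
\int JV=-\int w''(uV)'-\eta h,\qquad \int w''(\bu V)'=\int w(\bu V)'''-\eta h.
\]
Recalling that $\bu'''=V+R$, we arrive at
\[
\frac d{dt}E(w)+D\leq\eta\dot m+\int w''(wV)'-\int JR.
\]
The last integral is $O(t^{q-1}\sqrt D)$, and
\[
\int w''(wV)'=-\frac32\int V'|w'|^2-\int V''ww'-[V']\,h\,w'|_{\xi=0}\lesssim E(w)+\|w\|_\infty\|w'\|_\infty.
\]
As long as $\|w\|_\infty\leq c_0$, Lemma \ref{L:2} and \eqref{eq:w} therefore imply
\begin{equation}\label{eq:rel}
\frac d{dt}E(w)+\frac D2\leq\eta\dot m+C\big(E(w)+\delta^2+t^{2q-2}\big).
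\end{equation}
We integrate from $t_0$, where $E(w)=m=0$, and integrate $\eta\dot m$ by parts. For $S:=\sup_{[t_0,t]}\sqrt{E(w)}$ we find $S^2\lesssim t^p(S+\delta)+tS^2+\delta^2+t^{2q-1}$. Since $\delta\leq t^p$, this gives $\|w(t)\|_\infty\lesssim t^p$. By continuity, the bound $\|w\|_\infty\leq c_0$ persists on $[t_0,T]$ if $T$ is small. The integrated inequality also shows that $E(w(t))\to0$ as $t\to t_0$. Finally, \eqref{eq:mu} follows on dividing \eqref{eq:rel} by $\eta$, because $\dot\eta/\eta\geq p/(2t)$.
\end{proof}

\subsection{\bf An adjoint solution}
We now construct a test function which solves the adjoint of the equation linearized at $W$, up to a small error, and has the same singularity as $\ln W$. What matters is the sign of the number $\beta$ below. The factorization $\p_s^2s^2\p_s^2=(\p_ss\p_s)^2$ used in the proof is taken from \cite{GKO}.

\begin{lemma}\label{L:4}
For large $\lambda$ there is $\varphi=\varphi(\xi)\in C^\infty(\R\setminus\{0\})$, vanishing for $|\xi|\geq2\lambda^{-1/2}\ln^3\lambda$, such that:
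\begin{itemize}
\item[$(a)$] $\Gamma:=\xi^2\varphi'-2\xi$ satisfies $\Gamma(0\pm)=\Gamma'(0\pm)=0$ and $\|\Gamma''\|_\infty+\|\Gamma'''\|_1\lesssim\lambda^{1/2}$;
\item[$(b)$] $\|\lambda\varphi+(W\varphi')'''\|_1\lesssim\lambda^{-p}$;
\item[$(c)$] as $\lambda\to\infty$,
\[
\beta:=[\varphi-2\ln|\xi|]=\Big(\frac\pi6+o(1)\Big)\lambda^{-1/2},\qquad \kappa:=-[(W\varphi')'']=(2\pi+o(1))\lambda^{1/2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
On $\mathbb C\setminus(-\infty,0]$ we consider the operators
\[
\Theta:=s\p_s,\qquad \cA:=\p_ss\p_s,\qquad \cT:=\p_s^2s^3\p_s^2=\Theta(\Theta+2)\cA.
\]
Let $e_0(s):=2K_0(2\sqrt s)$, where $K_0$ is the modified Bessel function, so that $\cA e_0=e_0$. Put $e_{2l}:=s^le_0$ and $e_{2l+1}:=s^{l+1}e_0'$. Then
\[
(\cA-1)e_l=le_{l-1}+\lfloor l/2\rfloor^2e_{l-2},\qquad \Theta e_l=e_{l+1}+\lfloor l/2\rfloor e_l.
\]
Let $\cP$ be the real span of all $e_l$, and $\cP_1$ the span of those with $l\geq1$. By these triangular formulas, $1-\cA^2$ maps $\cP_1$ onto $\cP$, and $\cT$ maps $\cP$ into $\cP_1$. We can thus define $Z_0:=e_0$ and $Z_l\in\cP_1$ by $(1-\cA^2)Z_l=\cT Z_{l-1}$. Since $\cT e_0=2e_1+e_2$, the same formulas show that we may take
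\[
Z_1=\tfrac23e_1-\tfrac16(e_2+e_3).
\]
Each element of $\cP$ has the form $P_1(s)\ln s+P_2(s)$ with $P_1,P_2$ entire, and $P_1(0)=0$ on $\cP_1$. With $\ell:=\ln s+2\gamma_E$, where $\gamma_E$ is Euler's constant, the series of $K_0$ gives
\begin{equation}\label{eq:ser}
Z_0=-\ell+s(2-\ell)+O(s^2\ell),\qquad Z_1=-\tfrac23+s\big(\tfrac56-\tfrac\ell2\big)+O(s^2\ell).
\end{equation}
On the ray $s=iy$, $y\geq1$, the elements of $\cP$ and their derivatives are bounded by a power of $y$ times $e^{-\sqrt{2y}}$.

For small real $\alpha$ and $y>0$ we set $W_\alpha(y):=y^2+\alpha y^3$ and
\[
Y(y):=-2\operatorname{Im}\sum_{l=0}^{2p}(-i\alpha)^lZ_l(iy).
\]
Under $s=iy$, the operator $1+\p_y^2W_\alpha\p_y^2$ becomes $1-\cA^2+i\alpha\cT$. Hence
\begin{equation}\label{eq:Y}
Y+(W_\alpha Y'')''=\alpha^{2p+1}\widetilde Y,
\end{equation}
where $\widetilde Y$ is the real part of an element of $\cP_1$ evaluated at $iy$. In particular $\widetilde Y$ is bounded and $\widetilde Y'\in L_1(0,\infty)$.

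Write $Y=P(y)\ln y+\widetilde P(y)$ with $P,\widetilde P$ entire. By \eqref{eq:ser} we have $P(0)=0$, $P'(0)=2+O(\alpha^2)$, and $Y(0)=\pi+O(\alpha)$. Moreover $P''(0)=0$, for otherwise $(W_\alpha Y'')''$ would be unbounded at $0$, contrary to \eqref{eq:Y}. Since $\operatorname{Im}\ell=\pi/2$, the term $l=1$ contributes $\alpha(-4/3+\pi y/2)+O(y^2\ln y)$ to $Y$. So $F_\alpha:=2Y'/P'(0)$ satisfies
\begin{gather*}
\lim_{y\to0}\big(F_\alpha(y)-2\ln y\big)=4\gamma_E-2+\frac{\pi\alpha}2+O(\alpha^2),\\
(W_\alpha F_\alpha')''(0)=-\pi+O(\alpha),\qquad \|F_\alpha+(W_\alpha F'_\alpha)'''\|_1\lesssim|\alpha|^{2p+1}.
\end{gather*}
Near $0$, the function $y^2F_\alpha'-2y$ has the form $y^2P_3(y)+y^3P_4(y)\ln y$ with $P_3,P_4$ entire.

Finally, take $\alpha:=1/(6\sqrt\lambda)$ and $y:=\sqrt\lambda|\xi|$. Then $W(\xi)=\lambda^{-1}W_{\pm\alpha}(y)$ for $\pm\xi>0$. We define $\varphi(\xi):=F_{\pm\alpha}(y)$ for $\pm\xi>0$, cut off smoothly between $y=\ln^3\lambda$ and $y=2\ln^3\lambda$. The errors due to the cut-off are smaller than any power of $1/\lambda$. The claims follow by scaling; in particular $\beta=\pi\alpha+O(\alpha^2)$.
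\end{proof}

\subsection{\bf Proof of Proposition \ref{P:1}}
Let $z:=\delta+m/12$. The integral in the definition of $\mu$ is $O(T(\delta+t^Q))$, and $\mu\geq\delta$. Hence, for small $T$ and almost all $t$ with $\mu(t)\geq t^Q$,
\begin{equation}\label{eq:z}
\mu/2\leq z\leq\mu+E(w)/\eta.
\end{equation}
As $z$ is continuous, it suffices to show that $\mu(t)\geq t^Q$ on $(t_0,T)$.

Suppose this fails, and set $t_1:=\inf\{t:\mu(t)<t^Q\}$ and $\e:=t_1^p$. Since $\mu$ is monotone,
\[
\max\{\delta,t^Q\}\leq\mu(t)\leq t_1^Q=\e^{3-\nu}\qquad\text{on $(t_0,t_1)$.}
\]
In particular $t_0\leq t_1^2$. Lemma \ref{L:3} gives $\|w\|_\infty\lesssim\e$ on $[t_0,t_1]$, and
\begin{equation}\label{eq:n}
\int_{t_0}^{t_1}n^2\,dt\lesssim\e^{4-\nu},\qquad \int_{t_0}^{t_1}\frac{E(w)}{t\eta}\,dt\lesssim\e^{3-\nu}.
\end{equation}
We introduce
\[
\lambda_1:=t_1^{-1}\ln^6(1/t_1),\qquad \lambda_2:=t_1^{-1-1/p},\qquad t_2:=t_0+\lambda_2^{-1}\ln2,
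\]
and the notation $\widehat F(\lambda):=\int_{t_0}^{t_1}e^{-\lambda(t-t_0)}F(t)\,dt$.

\medskip
\noindent\emph{Step 1: the neck is low on average.} We claim that
\begin{equation}\label{eq:low}
\int_{t_2}^{t_1}h\,dt\lesssim t_1^{-2}\e^3.
\end{equation}
On $[t_2,t_1]$ we have $\eta\gtrsim\lambda_2^{-p}=t_1\e$. Let $\mathcal B$ be the set of times in $[t_2,t_1]$ at which $h>\e^{2+2\nu}$. Outside $\mathcal B$, Lemma \ref{L:2} gives $h\lesssim N+\e^{1+\nu}\eta^{-2}N$. By \eqref{eq:n}, these times contribute $O(t_1^{-2}\e^3)$ to the integral.

On $\mathcal B$, the same lemma gives $N\gtrsim t_1^2\e^{3+\nu}$. Therefore $|\mathcal B|\lesssim t_1^{-2}\e^{1-2\nu}$. For small $T$, the number $b:=\e^{1-3\nu}$ thus satisfies $2|\mathcal B|\leq b\leq t_1-t_2$.

Let $\rho:=\e^{3/5}$, let $\theta_\rho$ be a standard mollifier supported in $|\xi|\leq\rho$, and put $y(t):=\int w\,\theta_\rho(\xi)\,dx$. Lemma \ref{L:2} gives $|h-y|\lesssim\rho n$. Since $u\lesssim\e$ for $|\xi|\leq\rho$, we infer from \eqref{eq:w} that
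\[
|\dot y|=\Big|\int\big(J+uR+w(V-1)\big)\theta_\rho'\Big|\lesssim\e^{1/2}\rho^{-3/2}n+\e^4.
\]
Each $t\in\mathcal B$ lies in a subinterval of $[t_2,t_1]$ of length $b$. This subinterval contains a time $\tau\notin\mathcal B$ with $n(\tau)^2\lesssim\e^{4-\nu}/b$. Integrating $\dot y$ from $\tau$ to $t$, we get
\[
|y(t)|\lesssim\e^{2+2\nu}+\big(\rho b^{-1/2}+b^{1/2}\e^{1/2}\rho^{-3/2}\big)\e^{2-\nu/2}.
\]
Consequently
\[
\int_{\mathcal B}h\,dt\lesssim|\mathcal B|\,\e^{2+2\nu}+\big(\rho b^{1/2}+b^{3/2}\e^{1/2}\rho^{-3/2}\big)\e^{2-\nu/2}\lesssim t_1^{-2}\e^3+\e^{3.06}+\e^3,
\]
which proves \eqref{eq:low}.

\medskip
\noindent\emph{Step 2: the transferred mass lifts the neck.} Let $G:=\int|w''|^2$. We claim that, for $\lambda\in\{\lambda_1,\lambda_2\}$,
\begin{equation}\label{eq:key}
\widehat h=\widehat\delta+\frac{\beta\lambda}{\kappa}\,\widehat m+\frac1\kappa\,\widehat G+O\big(t_1^{-4}\e^{3-3\nu/4}\big).
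\end{equation}
Note that $t_1^{-1}\leq\lambda\leq t_1^{-2}$, and that the function $\varphi$ of Lemma \ref{L:4} is supported in $|\xi|\lesssim\sqrt{t_1}$. In this step $F_1\simeq F_2$ means that
\[
|F_1-F_2|\lesssim\lambda^2\big(n^{3/2}+\e n+\e^4\big)\qquad\text{for almost all $t\in(t_0,t_1)$.}
\]

Let $\zeta:=\varphi-\ln\bu$ and
\[
\psi:=\bu\zeta'=(\bu/\xi^2)\Gamma-\xi^2(\bu/\xi^2)'.
\]
By Lemma \ref{L:4}$(a)$, we have $|\p_x^i\psi|\lesssim\lambda^{1/2}|\xi|^{2-i}$ for $i\leq2$, $\psi'''\in L_1$, and $|\zeta'|\lesssim\lambda^{1/2}$. Moreover $\psi=\psi''=0$ at $x=\pm1$. The jump of $\zeta$ is $\beta+\gamma(t)$, where $\gamma:=-[\ln\bu'']$ satisfies $|\gamma|+t_1|\dot\gamma|\lesssim\e$. We consider
\[
\Phi:=\cH(u)-\cH(\bu)+\int w\zeta+(\beta+\gamma)m.
\]
Let $\rho:=C\|w\|_\infty^{1/2}$, with $C$ so large that $|w|\leq\bu/2$ for $|\xi|\geq\rho$. Then $\rho\lesssim n^{1/2}$, and $u\lesssim\rho^2$ for $|\xi|\leq2\rho$. The non-negative function $u\ln(u/\bu)-w$ is at most $w^2/\bu$ for $|\xi|\geq\rho$, and it is $O(\rho^2(1+\ln(\rho/|\xi|)))$ for $|\xi|\leq\rho$. Its integral is thus $O(\rho^3)$, whence
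\begin{equation}\label{eq:Phi}
\Phi=\int w\varphi+\beta m+O(n^{3/2}+\e n),\qquad \Phi(t_0)=\delta\int\varphi+O(\delta^{3/2}).
\end{equation}

We now differentiate $\Phi$. By \eqref{eq:bu} we have $\frac d{dt}\cH(\bu)=\int V\bu'=-\int|\bu''|^2+O(\e^4)$. Furthermore $\int\bu''w''=\eta w'|_{\xi=0}-\int\bu'''w'$. Lemma \ref{L:1}$(ii)$ and Lemma \ref{L:2} then give
\begin{equation}\label{eq:d1}
\frac d{dt}\big(\cH(u)-\cH(\bu)\big)\simeq-G-2\int\bu''w''\simeq-G-2\int V'w.
\end{equation}
Testing \eqref{eq:w} with the Lipschitz continuous function $\zeta+(\beta+\gamma)H$, we find
\begin{equation}\label{eq:d2}
\frac d{dt}\Big(\int w\zeta+(\beta+\gamma)m\Big)\simeq\int w(\p_t\zeta+V\zeta')+\int J\zeta'.
\end{equation}
To treat the last integral, let $\chi$ be a cut-off at scale $\rho$, equal to $1$ for $|\xi|\leq\rho$ and to $0$ for $|\xi|\geq2\rho$. Then
\[
\int J\zeta'=\int\chi J\zeta'+\int(1-\chi)ww'''\zeta'+\int\big((1-\chi)\psi\big)''w'.
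\]
By the Cauchy--Schwarz inequality, the first two terms on the right are $O(\lambda^{1/2}\sqrt D\rho^{3/2})$. By Lemma \ref{L:2}, we have $\int(\chi\psi)''w'=O(\lambda^{1/2}\rho n)$. Therefore
\begin{equation}\label{eq:d3}
\int J\zeta'\simeq\int\psi''w'=-\int\psi'''w-[\psi'']h.
\end{equation}
Away from $\xi=0$, the relations \eqref{eq:bu} yield
\[
\p_t\zeta+V\zeta'-\psi'''=2V'+R'+(V-1)\varphi'-(\bu\varphi')'''.
\]
We write $\bu\varphi'=W\varphi'+r(2\xi+\Gamma)$. Then \eqref{eq:close} and Lemma \ref{L:4} show that
\[
\big\|(V-1)\varphi'-(\bu\varphi')'''-\lambda\varphi\big\|_1\lesssim\lambda^2\e,\qquad |[\psi'']+\kappa|\lesssim\lambda^2\e.
\]
When we add \eqref{eq:d1} and \eqref{eq:d2} and use \eqref{eq:d3}, the terms $2\int V'w$ cancel. We obtain $\dot\Phi\simeq\lambda\int w\varphi+\kappa h-G$, and so, by \eqref{eq:Phi},
\[
\dot\Phi-\lambda\Phi\simeq\kappa h-\beta\lambda m-G.
\]
We multiply by $e^{-\lambda(t-t_0)}$ and integrate over $(t_0,t_1)$. The boundary term at $t_1$ is smaller than any power of $t_1$. Lemma \ref{L:4}$(b)$ gives $\lambda\int\varphi=-\kappa+O(\lambda^{-p})$, so that $\Phi(t_0)=-\kappa\widehat\delta+O(\e^{4-\nu})$. Finally, \eqref{eq:n} and H\"older's inequality give $\int_{t_0}^{t_1}(n^{3/2}+\e n)\,dt\lesssim\e^{3-3\nu/4}$. This proves \eqref{eq:key}.

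\medskip
\noindent\emph{Step 3: the contradiction.} By Lemma \ref{L:4}$(c)$ we have $\beta\lambda/\kappa=1/12+o(1)$, and \eqref{eq:z} implies $|m|\lesssim z$. For small $T$, the first two terms on the right of \eqref{eq:key} thus add up to a number between $\widehat z/2$ and $2\widehat z$.

We subtract twice \eqref{eq:key} for $\lambda_2$ from \eqref{eq:key} for $\lambda_1$. The weight $e^{-\lambda_1(t-t_0)}-2e^{-\lambda_2(t-t_0)}$ is at most $1$, and it is non-positive on $[t_0,t_2]$. Since $h\geq0$, the left-hand side is bounded above by the integral in \eqref{eq:low}. The terms containing $G$ give a non-negative contribution, because $G\geq0$ and $\kappa(\lambda_2)\geq2\kappa(\lambda_1)$. As $p\nu/4\geq6$, we are left with
\[
\widehat z(\lambda_1)\lesssim\widehat z(\lambda_2)+t_1^{-4}\e^{3-3\nu/4}\leq\widehat z(\lambda_2)+t_1^2\e^{3-\nu}.
\]
On the one hand, $z\geq t^Q/2$ gives
\[
\widehat z(\lambda_1)\gtrsim\lambda_1^{-Q-1}=\e^{3-\nu}\,t_1\ln^{-6Q-6}(1/t_1).
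\]
On the other hand, $te^{-\lambda_2(t-t_0)}\leq t_0+\lambda_2^{-1}\leq2\lambda_2^{-1}$. So \eqref{eq:z} and \eqref{eq:n} give
\[
\widehat z(\lambda_2)\lesssim\e^{3-\nu}\lambda_2^{-1}=\e^{3-\nu}\,t_1^{1+1/p}.
\]
Altogether $\ln^{-6Q-6}(1/t_1)\lesssim t_1^{1/p}$, with a constant depending only on $p$ and $u_0$. Since $t_1\leq T$, this is false if $T$ is small enough. The proof of Proposition \ref{P:1} is complete. \qed

\section{The proof of Theorem \ref{T:1}}\label{S:4}

For each $t_0$ in a sequence tending to zero, we pick a strong solution on $[t_0,\infty)$ starting from $\bu(t_0)+t_0^{Q/2}$. These data are positive and converge to $u_0$ in $H^1$. We translate the solutions in time by $t_0$ and apply Lemma \ref{L:1}$(iii)$. A subsequence converges locally uniformly to a strong solution $u_2$ with $u_2(0)=u_0$. The time $T$ in Proposition \ref{P:1} does not depend on $t_0$, so in the limit
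\[
\int_{-1}^tu_2(t,x)\,dx\geq\int_{-1}^0u_0\,dx+6t^Q,\qquad 0<t\leq T.
\]
In view of \eqref{eq:u1}, we have $u_2(t)\neq u_1(t)$ for all $t\in(0,T]$. This proves Theorem \ref{T:1}. \qed

\begin{proof}[Proof of Corollary \ref{C:1}]
If $u$ is a strong solution of \eqref{eq:TFE}, then $(0,u)$ is a weak solution of \eqref{eq:S}, by Lemma \ref{L:1} and (S3). If $B<1<A$, then $c:=(1-B)/(A-1)$ is positive and $Ac+B=1+c$. In this case $g(t):=u((1+c)t)$ and $f:=cg$ also form a weak solution. Indeed, \eqref{eq:E2} and \eqref{eq:E1} reduce to Lemma \ref{L:1}$(ii)$ and (S3). We apply this to $u_1$ and $u_2$.
\end{proof}

\section{The proof of Theorem \ref{T:2}}\label{S:5}

We return to the interval $(0,L)$, and constants may now depend on the solution. Let $U:=(f,g)$ and
\[
K:=\begin{pmatrix}A&B\\1&1\end{pmatrix},\qquad \Sigma:=\begin{pmatrix}1&0\\0&B\end{pmatrix},\qquad S:=\Sigma K.
\]
The matrix $S$ is symmetric and positive definite. Put $F(v):=\frac12\int Sv'\cdot v'$.

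On a compact time interval on which $f$ and $g$ are positive, \eqref{eq:E1} shows that $U'''$ is square integrable. There the equation reads $\p_tU+(\operatorname{diag}(U)KU''')'=0$ in $L_2((H^1)')$, and we may use test functions in $L_2(H^1)$.

$(1)$ Let $\widetilde U$ be a second solution and $v:=\widetilde U-U$. As long as $\widetilde U$ is positive, testing with $-Sv''$ gives
\[
\frac d{dt}F(v)+c\|v'''\|_2^2\leq C\|v\|_\infty\|U'''\|_2\|v'''\|_2,\qquad c>0.
\]
Since $v$ has mean zero, $\|v\|_\infty^2\leq CF(v)$, and Gronwall's lemma yields $v=0$. By continuity, $\widetilde U$ stays positive and equal to $U$ on $[0,T]$.

$(2)$ We first prove eventual positivity, as is done for the Thin Film equation in \cite{BBD,BP}. Let $\bar U:=(\bar f,\bar g)$ and $v:=U-\bar U$. By \eqref{eq:E2} we have $\int_0^\infty\|U''\|_2^2\,dt<\infty$. So there is a time $t_*$ at which $F(v)$ is as small as we please. After $t_*$, and as long as $U$ is positive,
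\begin{equation}\label{eq:F}
\frac d{dt}F(v)=-\int\Sigma\operatorname{diag}(U)Kv'''\cdot Kv'''\leq0.
\end{equation}
Hence $\|v\|_\infty$ remains small, and $U$ remains positive, for all $t\geq t_*$.

The matrix $\operatorname{diag}(\bar U)K$ is self-adjoint and positive for the scalar product given by $S$. Moreover $\int Sv'''\cdot v'''\geq2(\pi/L)^4F(v)$. Thus \eqref{eq:F} implies
\[
\frac d{dt}F(v)\leq-2\omega\big(1-C\sqrt{F(v)}\big)F(v),\qquad t\geq t_*.
\]
It follows that $F(v)$ decays exponentially. Then $\sqrt{F(v)}$ is integrable in time, and the same inequality gives $F(v(t))\leq CF(v(t_*))e^{-2\omega(t-t_*)}$.

To see that $\omega$ is optimal, let $e$ be an eigenvector of $\operatorname{diag}(\bar U)K$ for the smaller eigenvalue, and take $v(0)=\e e\cos(\pi x/L)$ with $\e$ small. The above applies with $t_*=0$ and with constants independent of $\e$. It gives $\|v\|_\infty\leq C\e e^{-\omega t}$ and, by \eqref{eq:F}, $\int_0^\infty\|v'''\|_2\,dt\leq C\e$. The function $y:=\int Se\cdot v\cos(\pi x/L)\,dx$ satisfies
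\[
|\dot y+\omega y|\leq C\|v\|_\infty\|v'''\|_2.
\]
Therefore $|e^{\omega t}y(t)-y(0)|\leq C\e^2$, while $y(0)$ is a positive multiple of $\e$. For small $\e$, the solution decays no faster than $e^{-\omega t}$. \qed

\end{document}
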